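# Eccles's conjecture and the Lannes–Zarati homomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Eccles's conjecture on spherical classes for all suspensions, and show that it fails for $BSO(3)$. We compute the Lannes–Zarati homomorphism of every unstable module in all homological degrees $s\ge3$. This proves Hưng's algebraic spherical class conjecture and disproves its generalization to arbitrary unstable modules.

## 1. Introduction

Homology is reduced, with $\mathbb F_2$ coefficients, and $A$ is the Steenrod algebra. The spaces $X,Y$ and unstable modules $M$ are of finite type. Let
$$h:\pi_n^sX=\pi_nQX\to H_nQX\qquad(n>0)$$
be the Hurewicz map. Its algebraic counterpart is the Lannes–Zarati homomorphism [LZ]
$$\varphi_s^M:\operatorname{Ext}_A^{s,s+n}(M,\mathbb F_2)\to(\mathcal R_sM_*)_n .$$
Here $M_*$ is the dual of $M$, and $\mathcal R_sM_*$ is spanned by Dyer–Lashof monomials of length $s$.

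- **Eccles's conjecture** [Z1, Conj. 1.2]. If $X$ is connected and $h(f)\neq0$, then $f$ is detected by homology or by a primary operation in its stable mapping cone $C_f$.
- **Hưng's conjecture** [H1]. For $s\geq3$ and $n>0$, $\varphi_s^{\mathbb F_2}=0$.
- **The generalized algebraic conjecture** [HT; HPo, Conj. 2]. The same holds for every unstable $M$.

### Previous results

Hưng's conjecture was known for $s=3$ [H1, H2], $s=4$ [H4] and $s=5$ [HQT], and on decomposable elements [HPe]. The generalized conjecture was known for $H^*\mathbb{RP}^\infty$ when $s=3,4$ [HT], on certain decomposables [T], and on the image of the Singer transfer [HPo].

Zare [Z1] restricted the possible spherical classes for double suspensions. OpenAI [O] has announced a proof of Curtis's conjecture [Cu] on $Q_0S^0$, and hence of Eccles's conjecture for spheres. I cite that manuscript from memory, use no result from it, and claim no novelty for spheres in Theorem A. Curtis's conjecture concerns homotopy classes, whereas Hưng's concerns all of Ext.

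### New results

**Theorem A.** Let $X=\Sigma Y$ and $f\in\pi_n^sX$. Then $h(f)\ne0$ if and only if $f$ is nonzero in homology, or $Sq^{n+1-j}$ is nonzero on $H^jC_f$ for some $j\le n/2$. Thus Eccles's conjecture holds for all suspensions.

**Theorem B.** There is a class $f\in\pi_8^sBSO(3)$ of Adams filtration $2$ with $h(f)\neq0$. Thus Eccles's conjecture is false. It also fails for a finite complex, and for a torsion class in $\pi_8^sK(\mathbb Z/2,2)$.

For $x\in M_*$, put $Vx=xSq^{|x|/2}$ if $|x|$ is even, and $Vx=0$ otherwise. Recall that the lambda complex $M_*\otimes\Lambda$ computes Ext.

**Theorem C.** Let $M$ be unstable and $z\in\operatorname{Ext}_A^{s,s+n}(M,\mathbb F_2)$, with $n>0$.

1. If $M$ is the suspension of an unstable module and $s\ge2$, then $\varphi_s^M(z)=0$.
2. If $s\geq3$, then $\varphi_s^M(z)=(V^sx)^{2^s}$, where $x\in M_n$ is the coefficient of $\lambda_0^s$ in any cycle representing $z$.

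**Corollary D.** Hưng's conjecture is true. The generalized algebraic conjecture is false for $s=3$, $n=8$ and $M=\langle t,t^2,t^4,t^8\rangle\subset H^*\mathbb{RP}^8$.

We do not decide whether $h$ vanishes in Adams filtration $\geq 3$ for every space.

### Method

Kuhn and McCarty [KM] study the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ by replacing quadratic homotopy orbits with the Tate construction. Our use of Singer's construction in cohomology resembles this replacement. Singer's construction carries free modules to free modules over finite subalgebras of $A$, and this yields a splitting theorem (§3) and a vanishing theorem (§4). Their tower converts the latter into Theorem A. Their universal differential supplies the remaining step of Theorem C.

Passing to the last nonzero suspension and detecting a square in a mapping cone is an idea found in [Z2]. The divisibility argument in §4 goes back to Curtis and Wellington [Cu, We]. As I recall it, [O] combines these ideas, for spheres, with an Adem decomposition of the top square.

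## 2. Recollections

Write $Sq_cy=Sq^{|y|-c}y$. An unstable module is a suspension exactly when $Sq_0=0$. A bar over an algebra denotes its augmentation ideal.

**Singer functors** ([KM, §§2.3, 4], [LZ], [HPo, §2]). Put $Q^I=Q^{i_s}\cdots Q^{i_1}$. Call $I$ admissible if $i_{j+1}\le2i_j$ for all $j$. The excess of $Q^Ix$ is $i_s-i_{s-1}-\dots-i_1-|x|$.

For a locally finite right $A$-module $N$, the admissible $Q^Ix$ of nonnegative excess, with $x$ in a basis, form a basis of $\mathcal R_sN$. Those of negative excess vanish. Squaring $\mathcal R_{s-1}N\to\mathcal R_sN$ is injective. Its image is spanned by the basis elements of excess zero, and is the kernel of the surjection $\sigma:\mathcal R_sN\to\mathcal R_s\Sigma N$. In particular, $\sigma$ is injective in odd degrees.

By [KM, Thm. 1.16], the complex $\Sigma\mathcal R_s\Sigma^{s-1}N$ with the universal differential
$$\partial(Q^Ix)=\sum_{j\ge0}Q^IQ^{j-1}(\sigma xSq^j)\tag{1}$$
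computes the derived functors of the largest unstable submodule $\Omega^\infty N$.

Dually, let $D$ be the largest unstable quotient and $D_s$ its derived functors. For unstable $M$,
$$D_s\Sigma^{1-s}M\cong\Sigma R_sM,\qquad R_sM=(\mathcal R_sM_*)^*.\tag{2}$$
The map $\varphi_s^M$ evaluates an Ext cocycle on $D_s\Sigma^{1-s}M$.

Put $\mathrm{St}\,y=\sum_j t^{|y|-j}\otimes Sq^jy$. Its iterate $\mathrm{St}_s$ takes $GL_s$-invariant values in $\mathbb F_2[t_1,\dots,t_s]\otimes M$. These values generate $R_sM$ over the Dickson algebra, and $R_sM\subset R_1R_{s-1}M$.

**Wall's relations.** Let $A_w$ be generated by $Sq^1,\dots,Sq^{2^w}$, with $A_{-1}=\mathbb F_2$. Wall's presentation of $A_w$ ([Wa]; see [B, §4]) gives:

- **(W1)** $Sq^{2^j}Sq^{2^i}\in\bar A_{j-1}A_j$ if $i=j$ or $i\le j-2$.
- **(W2)** $\operatorname{Tor}_2^{A_w}(\mathbb F_2,\mathbb F_2)$ lies in degrees $\le2^{w+1}$.

**Extensions.** An *extension of $N$ in degree $n$* is an exact sequence
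$$0\to\mathbb F_2\omega\to E\to N\to0,\qquad|\omega|=n.$$
We identify $E$ with $N$ in all other degrees. The extension splits over $A_w$ exactly when some functional $\tau$ on $E^n$ has $\tau(\omega)=1$ and vanishes on $\bar A_wE$.

## 3. The Tate construction and a splitting theorem

For an $A$-module $K$, let $LK$ be spanned by symbols $[i,y]$ of degree $i+|y|$, with $i\in\mathbb Z$, linear in $y\in K$. The action is
$$Sq^p[i,y]=\sum_j\binom{i-j}{p-2j}[i+p-j,Sq^jy].\tag{3}$$
Binomial coefficients are those of the power series $(1+x)^{i-j}$. This is Singer's construction, the cohomological form of the Tate construction in [KM, §§2.2–2.4].

Write $t^a\mathrm{St}\,y=[a+|y|,y]$. The elements with $a\geq0$ span a submodule $RK$, which equals $R_1K$ when $K$ is unstable. Put $WK=LK/RK$.

By (3), $L$, $R$ and $W$ are exact functors from $A_{w-1}$-modules to $A_w$-modules. (The relations of $A_w$ hold because every $A_{w-1}$-module is a subquotient of a free $A$-module.) Multiplication by $t^{2^{w+1}}$ is $A_w$-linear. Shifting $K$ by a multiple $b$ of $2^{w+1}$ shifts $RK$ by $2b$.

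The first lemma is essentially from [AGM, §2].

**Lemma 3.1.** Let $w\geq0$ and $U=2^{w+1}$.

(a) The elements $Sq^{jU}$, $j\ge0$, freely generate a left $A_w$-submodule $B_w\subset A$. It contains $Sq^iA_{w-1}$ for all $i$.

(b) $\operatorname{Tor}_*^{A_w}(\mathbb F_2,LK)\cong\bigoplus_{j\in\mathbb Z}\Sigma^{jU-1}\operatorname{Tor}_*^{A_{w-1}}(\mathbb F_2,K)$.

*Proof.* (a) Let $B\subset A$ be dual to
$$\mathbb F_2[\xi_1,\dots,\xi_{w+1}]/(\xi_i^{2^{w+2-i}}:2\le i\le w+1).$$
It is a subcoalgebra containing every $Sq^i$, and Milnor's coproduct formula gives $A_wBA_{w-1}\subset B$. By Milnor–Moore, $B$ is free over $A_w$. Its Poincaré series shows that it has one generator in each degree $jU$. The functional $\xi_1^{jU}$ kills $\bar A_wA$ and is $1$ on $Sq^{jU}$. This proves (a).

(b) By the Adem relations, $[i,\theta]\mapsto Sq^{i+1}\theta$ is an $A_w$-linear map $\Sigma LA_{w-1}\to B_w$ in large degrees. There it is onto by (a), and both sides have dimension $\dim A_{w-1}$ in each degree. By periodicity, $LA_{w-1}$ is therefore $A_w$-free on the $[jU-1,1]$, $j\in\mathbb Z$.

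It is also free as a right $A_{w-1}$-module, and $LK=LA_{w-1}\otimes_{A_{w-1}}K$. The right action on $\mathbb F_2\otimes_{A_w}LA_{w-1}$ is trivial for degree reasons. Change of rings gives (b). ∎

**Lemma 3.2.** Let $K$ be a finite $A_{w-1}$-module, and let $n\equiv-1\pmod{2^{w+1}}$.

(a) If $\operatorname{Tor}_1^{A_{w-1}}(\mathbb F_2,K)$ vanishes in degrees divisible by $2^{w+1}$, then the connecting map
$$\operatorname{Ext}^1_{A_w}(RK,\Sigma^n\mathbb F_2)\to\operatorname{Ext}^2_{A_w}(WK,\Sigma^n\mathbb F_2)$$
is injective.

(b) If $K$ lies in degrees $\le b$ and $n>2b-1+2^{w+1}$, its target is zero.

*Proof.* Part (a) follows from Lemma 3.1(b). Part (b) follows from (W2), since $WK$ lies in degrees $\le2b-1$. ∎

Now fix $T=2^v$ with $v\geq1$.

**Lemma 3.3.** If $\epsilon>0$, every $A_v$-extension $E$ of $R\Sigma^\epsilon\mathbb F_2$ in degree $2T-1$ splits.

*Proof.* The module begins in degree $2\epsilon$, so we may assume $\eta=T-\epsilon>0$. Let $w\ge0$ be least with $\eta\le2^w$. Then $w\le v$. With $y$ the generator of $\Sigma^\epsilon\mathbb F_2$, the module has basis
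$$y_p=[T+\eta-1-p,\,y],\qquad |y_p|=2T-1-p,\qquad p\le2\eta-1.$$
Since $2\eta-1<2^{w+1}$, it suffices to split $E$ over $A_w$.

First, $E$ splits over $A_{w-1}$. This is clear for $w=0$. For $w\geq1$, apply Lemma 3.2 with $w-1$ in place of $w$. The relevant $\operatorname{Tor}_1$ lies in degrees $T-\eta+2^i$ with $i\le w-2$. None is divisible by $2^w$, as $2^{w-1}<\eta\le2^w$. The inequality in part (b) is $2\eta>2^w$.

Choose a splitting functional $\tau$ over $A_{w-1}$. We must arrange that $\tau(Sq^{2^w}y_{2^w})=0$.

If $\eta=2^w$, then (3) gives $Sq^{2^w}y_{2^w}=y_0$ and $Sq^{2^i}y_{2^i}=0$ for $i<w$, in $R\Sigma^\epsilon\mathbb F_2$. Add the functional dual to $y_0$ to $\tau$ if necessary.

If $\eta<2^w$, let $2^\rho$ exactly divide $\eta$. Then $\rho\le w-2$ and $2^w+2^\rho\le2\eta-1$. By (3), $y_{2^w}=Sq^{2^\rho}y_{2^w+2^\rho}$. Now (W1) gives $\tau(Sq^{2^w}y_{2^w})=0$. ∎

**Proposition 3.4.** Let $K$ be a finite $A_{v-1}$-module. Suppose some module map $F\to K$ is bijective in degrees $\le0$, where $F$ is free on generators of negative degree. Then
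$$\operatorname{Ext}^1_{A_v}(RK,\Sigma^{2T-1}\mathbb F_2)=0.$$

*Proof.* Filtering by degree and using Lemma 3.3, we see that this group vanishes for $K^{>0}$. So we may assume $K=F/F^{>0}$. For $0\le w<v$, the module $F$ is $A_w$-free. Hence $\operatorname{Tor}_1^{A_w}(\mathbb F_2,K)$ lies in degrees between $1$ and $2^w$.

Let $E$ be an extension. By Lemma 3.2 with $w=v-1$, it has a splitting functional $\tau$ over $A_{v-1}$. We claim that $\tau$ splits the restriction of $E$ to $R(K^0)$ over $A_v$.

The space $K^0$ is spanned by elements $Sq^ry$ with $|y|=-r$ and $1\le r\le T/2$. In $RK$,
$$Sq^T[r-1,y]=[T-1,Sq^ry].$$
Indeed, the terms of (3) with $j>r$ vanish in $K$. Those with $j<r$ vanish because $0\le r-1-j<T-2j$. The remaining coefficient is $\binom{-1}{T-2r}=1$. Thus (W1) gives
$$\tau(Sq^T[T-1,Sq^ry])=\tau(Sq^TSq^T[r-1,y])=0,$$
which proves the claim.

The image of $E$ in $\operatorname{Ext}^2_{A_v}(WK,\Sigma^{2T-1}\mathbb F_2)$ therefore restricts to zero on $W(K^0)$. So it comes from $W(K/K^0)$, whose $\operatorname{Ext}^2$ vanishes by Lemma 3.2(b) with $b=-1$. By Lemma 3.2(a), $E$ splits. ∎

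## 4. Vanishing of the top square

Let $E$ be an $A$-extension of an unstable module $N$ in degree $2k+1$. Define its *top square* $c:N^k\to\mathbb F_2$ by $Sq^{k+1}u=c(u)\omega$.

**Theorem 4.1.** Let $M$ be unstable and $k$ odd. Suppose that $r\ge2$, or that $r=1$ and $Sq_0M\subset Sq^1M$. If the top square $c$ of an extension of $R_rM$ in degree $2k+1$ vanishes on $\bar AR_rM$, then $c=0$.

*Proof for $r=1$.* Suppose $c\ne0$. Let $T=2^v\geq2$ exactly divide $k+1$.

*Step 1: divisibility.* Choose $u=t^{\delta-1}\mathrm{St}\,x$ with $c(u)=1$ and $m=|x|$ maximal. The hypothesis forces $M^0=0$, so $m>0$. Put $q=m+\delta$, and let $2^\rho$ exactly divide $q$.

If $\delta>2^\rho$, then (3) shows that $Sq^{2^\rho}(t^{\delta-1-2^\rho}\mathrm{St}\,x)$ is $u$ plus terms $t^a\mathrm{St}\,x'$ with $|x'|>m$. This contradicts the choice of $u$. Hence $\delta\le2^\rho$. Since $k+1=2q-\delta$, it follows that
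$$T\mid m,\qquad \delta=T+\Delta,\qquad \Delta\geq0,\qquad 2T\mid\Delta.$$

*Step 2: decomposing the square.* For $\kappa>T$ with $\kappa\equiv T\pmod{2T}$, the Adem relations give
$$Sq^\kappa=Sq^TSq^{\kappa-T}+\sum_{l<v}Sq^{\kappa-2^l}Sq^{2^l}.$$
Apply the corresponding relation to each $Sq^{\kappa-2^l}$, and iterate. The resulting terms are indexed by sequences $I=(v=l_0>\dots>l_j\ge0)$. Put
$$a_I=2^{l_j},\qquad\theta_I=Sq^{2^{l_j}}\cdots Sq^{2^{l_1}},\qquad c_I=a_I+2|\theta_I|-1,$$
with $\theta_I=1$ when $j=0$. For $y$ of degree $\kappa-1$ we obtain
$$Sq^\kappa y=\sum_ISq^{a_I}b_I(y),\qquad b_I(y)=Sq_{c_I}\theta_Iy.\tag{4}$$
Here $a_I+|\theta_I|\le T$, so $c_I<2T$. Since $2T\mid\Delta$, the Cartan formula and instability give
$$b_I(t^\Delta y)=t^{2\Delta}b_I(y)\quad\text{in }RM.\tag{5}$$

*Step 3: a universal example.* Let $\tilde M$ be the unstable module with generators $\iota,\iota'$ of degrees $m,2m-1$ and the relation $Sq^m\iota=Sq^1\iota'$. By hypothesis, there is a map $g:\tilde M\to M$ with $g(\iota)=x$. Put
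$$K=B_{v-1}\iota+A_{v-1}\iota'\subset\tilde M.$$
As an $A_{v-1}$-module, $K$ is generated by $\iota'$ and the $Sq^{jT}\iota$ with $jT<m$. All these generators have degree less than $2m$. They satisfy no relation in degrees $\le2m$. This follows from Lemma 3.1(a), because $T\mid m$ and the free unstable module on $\iota$ agrees with $\Sigma^mA$ through degree $2m$. Proposition 3.4, shifted by $2m$, gives
$$\operatorname{Ext}^1_{A_v}(RK,\Sigma^{4m+2T-1}\mathbb F_2)=0.\tag{6}$$

Let $u_0=t^{T-1}\mathrm{St}\,\iota\in R\tilde M$. By (3), $\theta_Iu_0$ involves only $\mathrm{St}(\theta\iota)$ with $|\theta|<T/2$, so that $\theta\in A_{v-2}$. Lemma 3.1(a) then shows that $b_I(u_0)\in RK$. By (4) and instability,
$$\sum_ISq^{a_I}b_I(u_0)=Sq^{2m+T}u_0=0.$$

The map $t^{2\Delta}Rg:RK\to RM$ is $A_v$-linear and carries degree $4m+2T-1$ to degree $2k+1$. By (6), it has an $A_v$-linear lift $\gamma:RK\to E$. By (5), $\gamma(b_I(u_0))=b_I(u)$. Hence in $E$,
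$$Sq^{k+1}u=\sum_ISq^{a_I}b_I(u)=\gamma\Big(\sum_ISq^{a_I}b_I(u_0)\Big)=0.$$
This contradicts $c(u)=1$.

*Proof for $r\ge2$.* Let $e_r$ be the product of the nonzero linear forms in $r$ variables. Put $e=e_{r-1}$ and $M'=eR_{r-1}M$. The ideal $(e)$ is $A$-invariant and $|e|$ is odd. Since $Sq^1Sq_0=0$,
$$Sq_0(ey)=e^2Sq_0y=Sq^1(Sq_1e\cdot Sq_0y)\in Sq^1M'.$$
So the case $r=1$ applies to $M'$.

Elements of $R_1R_{r-1}M$ are sums of terms $P\cdot\mathrm{St}_rx$, where the polynomial $P$ is invariant under the stabilizer in $GL_r$ of the outer variable $t$. This stabilizer has odd index. Summing over its cosets gives an $A$-linear retraction $\psi:R_1R_{r-1}M\to R_rM$.

Every element of odd degree in $R_rM$ is a multiple of $e_r$, the only Dickson generator of odd degree. Since $e_r=t\,\mathrm{St}\,e$, such an element lies in $R_1M'$. Thus $\psi:R_1M'\to R_rM$ is onto in degree $k$. Pull back the extension along this map and apply the case $r=1$. ∎

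## 5. Proof of Theorem A

We need a classical lemma. Here $\sigma$ is the homology suspension.

**Lemma 5.1.** Let $g\in\pi_{2k}\Omega B$ have Hurewicz image $\xi^2$, with $k\ge1$. Let $u\in H^{k+1}B$ satisfy $u^2=0$. In the cone of the adjoint $S^{2k+1}\to B$, with top class $\omega$, we have $u^2=\langle u,\sigma\xi\rangle\omega$.

*Proof.* The adjoint is zero in homology, so $\omega\neq0$. Let $F$ be the fibre of the squaring map $K(\mathbb Z/2,k+1)\to K(\mathbb Z/2,2k+2)$. As a space, $\Omega F\simeq K(\mathbb Z/2,k)\times K(\mathbb Z/2,2k)$.

In the cobar spectral sequence converging to $H^*F$, the class $[\iota_k|\iota_k]$ represents the square, so it is a boundary. Hence some $y\in H^{2k}\Omega F$ has reduced coproduct $\iota_k\otimes\iota_k$. No class from $K(\mathbb Z/2,k)$ has this property, so $y$ detects $\pi_{2k}\Omega F$.

For any lift $B\to F$ of $u$, the composite $S^{2k+1}\to F$ is therefore detected by $\langle y,\xi^2\rangle=\langle u,\sigma\xi\rangle$. Finally, $u^2=0$ in the cone exactly when some lift extends over the cone. ∎

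Let $P_dY$ be the reduced Goodwillie tower of $\Sigma^\infty QY$. Its fibres are the extended powers $D_dY$. We use the following facts from [KM, Props. 1.2, 1.3, Thm. 1.6(c), §§2.3, 6.5].

- The map $H_*D_dY\to H_*P_dY$ is injective, and $H_*QY\to H_*P_dY$ is onto. Indeed, each Dyer–Lashof monomial in $E^1$ represents the corresponding monomial in $H_*QY$.
- For connected $Y$, the kernel of the second map is spanned by the monomials of weight $>d$. Here $\mathcal R_s$ has weight $2^s$ and weights add under products.
- The maps $\Sigma P_dY\to P_d\Sigma Y$ are compatible with $\sigma$.
- The stable pinch map induces a coproduct on $\bigoplus_d H_*D_dY$ whose primitives are $\mathcal R_*H_*Y$.

For a suspension $X$, the Hopf algebra of $QX$ is primitively generated, with primitives $\mathcal R_*H_*X$ [CLM]. In particular, squares vanish in $H^*QX$.

*The "if" direction.* Suppose $h(f)=0$. Then $f$ is zero in homology, and the top class is nonzero in the cone of $S^n\to QX$. This cone is a space, and it maps stably to $C_f$ with degree one on the top cell. Instability shows that the stated operations vanish.

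*The "only if" direction.* Suppose $f$ is zero in homology and $h(f)\ne0$. Then $h(\Sigma^lf)=0$ for large $l$. It suffices to prove the conclusion for a suspension of $f$, so we may assume $h(f)\neq0$ and $\sigma h(f)=0$. Since $h(f)$ is primitive,
$$h(f)=\xi^2,\qquad n=2k,\qquad\xi=\sum_s\xi_s,\quad\xi_s\in\mathcal R_sH_*X.$$
Each $\xi_s$ is annihilated by $\bar A$, because $(\xi Sq^i)^2=\xi^2Sq^{2i}=0$ for $i>0$. Let $r$ be least with $\xi_r\ne0$.

*Step 1: desuspension.* Consider the images in $H_{2k-1}P_dY$ of $\Sigma^{-1}f\in\pi_{2k-1}QY$. The first nonzero image is a class $y\in H_*D_dY$. The pinch map of $\Sigma^\infty Y$ is the sum of the two inclusions. Naturality of the tower and additivity of the Hurewicz map therefore show that $y$ is primitive.

Its degree is odd, so $\sigma y\ne0$. It follows that $d=2^{r+1}$ and $\sigma y=\xi_r^2$. Thus $y=Q^k\xi'$, where $\sigma\xi'=\xi_r$. Now
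$$0=ySq^1=(k-1)(\xi')^2,$$
so $k$ is odd. (Compare [Z1].)

*Step 2: an extension.* Put $d=2^r$ and $M=H^*X$. By Step 1, the map $g:S^{2k-1}\to P_dY$ is zero in homology. So $\Sigma H^*C_g$ is an extension of $\Sigma H^*P_dY$ in degree $2k+1$.

Homology suspensions are primitive, and $H_*QY\to H_*P_dY$ is onto. Hence $\Sigma H_*P_dY\to H_*P_dX$ lands in $\bigoplus_{s\le r}\mathcal R_sH_*X$. Project to $\mathcal R_r$ and dualize to get an $A$-linear map
$$\alpha:R_rM\to\Sigma H^*P_dY.$$
Let $E$ be the pullback of the extension along $\alpha$.

*Step 3: its top square.* Let $u\in(R_rM)^k$. The map $\sigma$ preserves weight and is injective on primitives of degree $k$. So there is a class $\bar u\in H^{k+1}Q\Sigma X$, supported in weight $2^r$, such that $\langle\bar u,\sigma y\rangle=\langle u,y_r\rangle$ for every primitive $y$ of degree $k$.

This class belongs to $H^*P_d\Sigma X\subset H^*Q\Sigma X$, where $Sq^{k+1}\bar u=0$. It restricts to the suspension of $\alpha(u)$ on $\Sigma^2P_dY$.

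Both $\Sigma^2C_g$ and the cone of $S^{2k+1}\to Q\Sigma X$ map stably to the cone of $S^{2k+1}\to P_d\Sigma X$, with degree one on the top cell. Comparing $Sq^{k+1}\bar u$ in these cones and using Lemma 5.1 gives
$$c(u)=\langle\bar u,\sigma\xi\rangle=\langle u,\xi_r\rangle.$$

Thus $c$ is nonzero and vanishes on $\bar AR_rM$. Since $Sq_0M=0$, Theorem 4.1 forces $r=0$. Then $E=H^*C_f$, and $Sq^{k+1}$ is nonzero on $H^kC_f$. ∎

## 6. Proof of Theorem C

The complex $N\otimes\Lambda$ [6A] has a basis of admissible monomials $x\lambda_I=x\lambda_{i_1}\cdots\lambda_{i_s}$, with all $i_j\geq0$. Its differential is determined by the Leibniz rule and
$$dx=\sum_{j\ge1}(xSq^j)\lambda_{j-1},\qquad d\lambda_i=\sum_{1\le j\le i/2}\binom{i-j}{j}\lambda_{i-j}\lambda_{j-1}.$$
The relations of $\Lambda$ are Dyer–Lashof Adem relations. So $q_a(x\lambda_I)=Q^I\sigma^ax$ defines a map to $\mathcal R_*\Sigma^aN$. The Adem relation
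$$Q^iQ^{-1}+Q^{-1}Q^i=\sum_{1\le j\le i/2}\binom{i-j}{j}Q^{j-1}Q^{i-j}$$
relates $d$ to the universal differential (1):
$$q_a(dw)=\partial q_{a-1}(w)+Q^{-1}q_a(w).\tag{7}$$

In nonnegative internal degrees, (7) shows that the maps $q_{s-1}$ on $N\otimes\Lambda_s$ form a natural chain map to the complex (1). On $H^0$ it is the inclusion of the $\bar A$-annihilated elements into $\Omega^\infty N$. Both complexes are exact in $N$, so it induces the derived transformation of this inclusion. Taking $N=\Sigma^{1-s}M_*$ shows that $q_0$ induces $\varphi_s^M$, as in [H3, CN].

We also write $z$ for a representing cycle.

**Lemma 6.1.** Suppose $s\ge1$, $\varphi_s^{\Sigma M}(z)=0$ and $\varphi_s^M(z)\ne0$. Then $n=2k$, and $R_{s-1}M$ has an extension in degree $2k+1$ whose top square is nonzero and vanishes on $\bar AR_{s-1}M$.

*Proof.* Let $P_\bullet\to M$ be a free resolution, and put $C=D(\Sigma^{2-s}P_\bullet)$. This is a complex of free unstable modules. So $Sq_0$ is injective on it, and $C/Sq_0C=\Sigma D(\Sigma^{1-s}P_\bullet)$.

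A cocycle for $z$ gives a map $\zeta:C_s\to\Sigma^{n+2}\mathbb F_2$. It vanishes on cycles because $\varphi_s^{\Sigma M}(z)=0$. By (2),
$$E=(Z_{s-1}C\oplus\mathbb F_2\omega)/\{da+\zeta(a)\omega : a\in C_s\}$$
is therefore an unstable extension of $\Sigma R_{s-1}M$ in degree $n+2$.

Since $\varphi_s^M(z)\ne0$, there are $a,b$ with $\zeta(a)=1$ and $da=Sq_0b$. Then $b$ is a cycle, and $Sq_0b=\omega$ in $E$. In particular, $n$ is even.

The quotient $\Sigma R_{s-1}M$ is a suspension, so $Sq_0E\subset\mathbb F_2\omega$. Hence $Sq_0Sq^i=Sq^{2i}Sq_0=0$ on $E$ for $i>0$. The required extension is $\Sigma^{-1}E$. ∎

**Lemma 6.2.** Suppose $s\geq1$, $\varphi_s^{\Sigma M}(z)=0$, and $n=2k>0$ with $k$ even. Then $\varphi_s^M(z)=(V^sx)^{2^s}$, where $x$ is the coefficient of $\lambda_0^s$ in $z$.

*Proof.* Extend $V$ to admissible monomials by $V(y\lambda_I)=(Vy)\lambda_{I/2}$, taken to be zero if some index is odd. Write $q=q_{-1}$. For $w$ of stem $n$, we claim that
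$$q(dw)=q(Vw)^2.\tag{8}$$
The last term of (7) vanishes because $|q(w)|\geq0$. In (1), instability of $M_*$ and the excess condition leave only $j=|y|/2$. That term is $Q^I((\sigma^{-1}Vy)^2)$, and the Cartan formula gives (8).

Write elements of positive length in admissible form as $w=\sum_iw_i\lambda_i$. Put
$$\pi w=w_0,\qquad\beta w=\sum_{i>0\text{ even}}w_i\lambda_{i-1}.$$
The relations of $\Lambda$ neither create nor remove a final $\lambda_0$. So $\pi d+d\pi=\beta$ and $\pi\beta=0$. For $z^j=\pi^jz$, induction gives $dz^{j+1}=\beta z^j$ for $0\le j<s$. Also $z^s=x$. By (8),
$$\sum_{i\ge k,\ i\text{ even}}Q^{i-1}q(z^j_i)=q(Vz^{j+1})^2.$$

The monomials on the left are distinct basis elements, of excess $2(i-k)$. The right side has excess zero. Hence $z_i^j=0$ for even $i>k$, and $q(z^j_k)=q(Vz^{j+1})$.

For $j=s-1$, this says $z_k^{s-1}=Vx$. For $j<s-1$, suspend and discard the terms of negative excess. Since $z^{j+1}_i=0$ for even $i>k$, we get
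$$q_0(z_k^j)=q_0\big((Vz_k^{j+1})\lambda_{k/2}\big).$$
Both arguments are sums of admissible monomials of nonnegative excess, so they are equal. Iterating,
$$z_k=(V^sx)\lambda_{k/2^{s-1}}\cdots\lambda_{k/2},$$
which is read as zero unless $2^s\mid n$.

Finally, $\varphi_s^{\Sigma M}(z)=0$ means that $z_i=0$ for all $i>k$. Thus $\varphi_s^M(z)=q_0(z_k\lambda_k)=(V^sx)^{2^s}$. ∎

*Proof of Theorem C.* (1) Let $M$ be a suspension and $s\geq2$, and suppose that $\varphi_s^{\Sigma M}(z)=0$. If $4\nmid n$, Lemma 6.1 and Theorem 4.1 give $\varphi_s^M(z)=0$. If $4\mid n$, Lemma 6.2 gives the same conclusion, since $V=0$.

For large $j$, the module $\mathcal R_s\Sigma^jM_*$ vanishes in degree $n+j$. Descending induction on $j$ proves (1).

(2) By (1), $\varphi_s^{\Sigma M}(z)=0$. If $4\mid n$, apply Lemma 6.2. Otherwise $V^sx=0$, and $\varphi_s^M(z)=0$ by Lemma 6.1 and Theorem 4.1 with $r=s-1\ge2$. ∎

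## 7. Corollary D and Theorem B

In stems $1$ through $6$, $\operatorname{Ext}_A(\mathbb F_2,\mathbb F_2)$ has basis
$$h_1,\quad h_1^2,\quad h_2,\quad h_0h_2,\quad h_0^2h_2=h_1^3,\quad h_2^2.$$

*Proof of Corollary D.* For $M=\mathbb F_2$ we have $M_n=0$ when $n>0$. So Theorem C(2) gives Hưng's conjecture.

Now let $M=\langle t,t^2,t^4,t^8\rangle$, with dual basis $x_1,x_2,x_4,x_8$. Consider $h_0^3$ on the submodule $\langle t^8\rangle$. The obstruction to extending it over $M$ lies in $\operatorname{Ext}^4$ of $M/\langle t^8\rangle$, in stem $7$. This group is zero, since $\operatorname{Ext}_A^4(\mathbb F_2,\mathbb F_2)$ vanishes in stems $3$, $5$ and $6$.

So some class $z$ has $x_8$ as its coefficient of $\lambda_0^3$. By Theorem C(2), $\varphi_3^M(z)=x_1^8\neq0$. ∎

*Proof of Theorem B.* Let $H=H^*BSO(3)$, the augmentation ideal of $\mathbb F_2[a,b]$, where $a=w_2$ and $b=w_3$. We have $Sq^1a^3=a^2b$ and $Sq^2a^2=b^2$. Thus $H/H^{\ge8}$ has a filtration with the following quotients.

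| Basis | Cohomology of | Ext in stem 7 |
|---|---|---|
| $a^3,\ a^2b$ | $S^6\cup_2e^7$ | $h_1$ |
| $a^2,\ b^2$ | $S^4\cup_\eta e^6$ | $h_2,\ h_0h_2$ |
| $ab$ | $S^5$ | $h_1^2$ |
| $b$ | $S^3$ | $0$ |
| $a$ | $S^2$ | $0$ |

So in stem $7$, $\operatorname{Ext}^s$ vanishes for $s\geq3$, both for $H/H^{\geq8}$ and for $H$.

Choose an $A$-map $H^{\ge8}\to\Sigma^8\mathbb F_2$ with $a^4\mapsto1$, and pull back $h_0^2$. By the vanishing above, this class extends to $z\in\operatorname{Ext}_A^{2,10}(H,\mathbb F_2)$, and $z$ is a permanent cycle in the Adams spectral sequence.

Since $p_1^2\equiv a^4\pmod 2$, the map $p_1^2:\Sigma^\infty BSO(3)\to\Sigma^8H\mathbb Z$ sends $z$ to $h_0^2$. Hence $z$ detects a class $f\in\pi_8^sBSO(3)$ of Adams filtration $2$, and
$$\langle p_1^2,f\rangle\equiv4\pmod8.$$

Let $\gamma$ be the universal bundle. The class $\gamma-3$ defines an infinite loop map $QBSO(3)\to BSO$. Composing with $f$ gives $\nu\in\widetilde{KO}(S^8)=\mathbb Z$.

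We have $\operatorname{ch}(\gamma\otimes\mathbb C)=1+e^y+e^{-y}$ with $p_1=y^2$, so its component in degree $8$ is $p_1^2/12$. The integer $\langle\operatorname{ch}(\nu\otimes\mathbb C),[S^8]\rangle$ is therefore odd. Thus $\nu$ is an odd multiple of a generator.

The octonionic Hopf bundle has $w_8\neq0$, and $w_8$ is additive on $\widetilde{KO}(S^8)$. So $w_8(\nu)\ne0$, and hence $h(f)\ne0$.

The same proof applies to a finite skeleton of $BSO(3)$ of dimension at least $9$.

Finally, Kuhn's lifting theorem [K] says that a class of Adams filtration $\geq s$ has Hurewicz image of weight $\geq2^s$. Thus $h(f)=x^4$, where $x$ generates $H_2BSO(3)$. This class remains nonzero under $w_2:BSO(3)\to K(\mathbb Z/2,2)$. The image of $f$ there is torsion and has Adams filtration at least $2$. ∎
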